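\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Supersimple groups acting on hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the supersimple groups, of arbitrary rank, which act on a Gromov hyperbolic space with two independent hyperbolic elements. Such a group $G$ has a definable normal subgroup $R$ with bounded orbits such that $\PSL_2(K)\leq G/R\leq \PGL_2(K)$ for an interpretable field $K$. The action is not assumed to be definable and the space need not be proper. In particular, the Cherlin--Zil$'$ber conjecture and its superstable and supersimple analogues hold for simple groups acting nontrivially on a hyperbolic space.

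We deduce that no supersimple group is a nondegenerate free product with amalgamation or is acylindrically hyperbolic, and we determine the supersimple subgroups of $\PGL_2$ which are not soluble-by-finite. The field is found by showing that the closure of the socle of $G/R$ is sharply $3$-transitive on the limit set.
\end{abstract}
\maketitle

\section{Introduction}

The Cherlin--Zil$'$ber conjecture asserts that an infinite simple group of finite Morley rank is an algebraic group over an algebraically closed field. It has a version for superstable groups \cite{Berline}, and in the larger class of supersimple groups one expects groups of Lie type. The conjecture is open, and even the case of rank $3$ was settled only by Fr\'econ \cite{Frecon}; see \cite{Tent} for a survey. Negative curvature is a natural place to look for counterexamples. Free groups and torsion-free hyperbolic groups are stable \cite{Sela}, and their centralizers resemble those of the hypothetical \emph{bad} groups.

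Poizat \cite{Poizat} showed that the only superstable nontrivial free product is $\mathbb Z_2*\mathbb Z_2$. Ould Houcine \cite{OH} then considered arbitrary actions of superstable groups on simplicial and real trees. He proved that an irreducible action yields an interpretable simple group acting nontrivially on a tree. He observed that a superstable amalgam $G_1*_AG_2$ with $[G_1:A]>2$ would therefore refute the superstable version of the conjecture, and he found properties of bad groups in a minimal configuration. The existence of these groups was left open.

We identify the simple group in question. We allow any geodesic Gromov hyperbolic space in place of a tree, and any supersimple group in place of a superstable one. As for trees, we call an isometric action \emph{nontrivial} if some element is hyperbolic, and \emph{irreducible} (or of general type) if there are two hyperbolic elements with no common fixed point at infinity.

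\begin{thm}\label{thm1}
Let $G$ be a supersimple group acting irreducibly on a hyperbolic space, and let $R$ be the kernel of the action of $G$ on its limit set. Then $R$ is definable, and there is an infinite interpretable field $K$ such that, up to definable isomorphism,
$$\PSL_2(K)\leq G/R\leq \PGL_2(K).$$
Moreover there are a nontrivial absolute value on $K$ and a constant $c>0$ such that, for every square $\lambda\in K^*$, the element $z\mapsto\lambda z$ has translation length $c\,\bigl|\log|\lambda|\bigr|$.
\end{thm}

Conversely, if $K$ is not algebraic over a finite field, it has a nontrivial real valuation, and every group between $\PSL_2(K)$ and $\PGL_2(K)$ acts irreducibly on the associated real tree. So the theorem says exactly which supersimple groups have an irreducible action.

\begin{cor}\label{cor1}
A simple supersimple group with a nontrivial action on a hyperbolic space is definably isomorphic to $\PSL_2(K)$ for an interpretable field $K$. If the group is superstable, for instance of finite Morley rank, then $K$ is algebraically closed.
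\end{cor}

On simplicial trees even $\PSL_2$ is excluded. In particular the amalgams of \cite[Corollary 1.5]{OH} do not exist.

\begin{thm}\label{thm2}
A supersimple group has no irreducible action on a simplicial tree. If it is a nontrivial amalgam $G_1*_AG_2$, then $A$ has index $2$ in both factors. If it is an HNN-extension, then the extension is ascending.
\end{thm}

\begin{cor}\label{cor2}
A supersimple group is not acylindrically hyperbolic. A finitely generated supersimple group has no irreducible action on a hyperbolic space.
\end{cor}

The next statement is due to Mustafin and Poizat \cite{MP} in the superstable case.

\begin{cor}\label{cor3}
Let $L$ be a field and let $G\leq\PGL_2(L)$ be supersimple as an abstract group. Then either $G$ is soluble-by-finite, or it is isomorphic to a group between $\PSL_2(K)$ and $\PGL_2(K)$ for an interpretable field $K$.
\end{cor}

Two difficulties have to be met. The action is unrelated to the definable structure, so stabilizers of boundary points need not be definable. Also, a connected supersimple group may have many generic types, so two generic sets need not meet, and the usual conjugacy arguments are unavailable.

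We first prove a maximum principle: bounded definable subsets of $G/R$ have dimension zero. It implies that the socle of $G/R$ is simple, of dimension $3k$, with generic centralizers of dimension $k$. We then show that definable abelian subgroups of dimension $k$ have dense orbits on the limit set. They are also equicontinuous, and this makes the closure of the socle sharply $3$-transitive. A theorem of Tits gives a linear representation, from which we interpret the field.

Section 2 collects the background. Sections 3 and 4 are purely geometric: they treat groups with at most two limit points and give a criterion for an action to be projective. Section 5 contains the maximum principle and the reduction to a simple group, and Section 6 verifies the criterion. Section 7 interprets the field. The results above are proved in Section 8, and Section 9 consists of remarks.

\section{Background}

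\subsection{Actions on hyperbolic spaces}
Our references are \cite{Gromov}, \cite[Section 3]{CCMT} and \cite[Chapters 3, 6, 7]{DSU}. Let $S$ be a geodesic $\delta$-hyperbolic space with base point $o$. We write $(x,y)$ for the Gromov product at $o$, extended to $\bar S=S\cup\partial S$. The notation $u\approx v$ means that $|u-v|$ is bounded in terms of $\delta$ alone. We fix a visual metric $\rho$ on $\partial S$. It is bounded and complete, and $\rho(\xi,\eta)$ is comparable to $e^{-\epsilon(\xi,\eta)}$ for some $\epsilon>0$.

For an isometry $g$, put $|g|=d(o,go)$ and $\ell(g)=\lim |g^m|/m$. If $\ell(g)>0$, then $g$ is \emph{hyperbolic}, and its only fixed points on $\partial S$ are its attracting and repelling points $g^+,g^-$. Two hyperbolic elements are \emph{independent} if these pairs are disjoint. For distinct $x,y\in\bar S$ we have
\begin{equation}\label{base}
(gx,gy)\approx (x,y)+|g|-(x,g^{-1}o)-(y,g^{-1}o).
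\end{equation}
In particular $g$ is bi-Lipschitz on $\partial S$. A set of isometries is \emph{bounded} if $|\cdot|$ is bounded on it. We use the following standard facts.

\smallskip
(H1) $\ell(g)\geq |g|-2(go,g^{-1}o)-c$, where $c$ depends only on $\delta$.

(H2) Suppose $g_jo\to\xi$ and $g_j^{-1}o\to\eta$, with $\xi,\eta\in\partial S$. Then $g_j\to\xi$ uniformly outside each neighbourhood of $\eta$ in $\bar S$. If $\xi\neq\eta$, then $g_j$ is hyperbolic for large $j$.

(H3) A group fixing three points of $\partial S$ is bounded. An unbounded group without hyperbolic elements has a single limit point, which is its only fixed point on $\partial S$. If a group fixes two distinct points of $\partial S$, then $|g|-\ell(g)$ is bounded on it. In such a group, if $|g_j|\to\infty$, then along a subsequence $g_jo$ tends to one of the two points and $g_j^{-1}o$ to the other.

(H4) Let $G$ act irreducibly, with limit set $\partial\subseteq\partial S$. Then $\partial$ is closed and has no isolated point, and the pairs $(g^+,g^-)$ are dense in $\partial\times\partial$. An unbounded normal subgroup acts irreducibly, with limit set $\partial$. The kernel $R$ of the action on $\partial$ is the largest bounded normal subgroup.

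\smallskip
By (H2) and (H4), an irreducible group can move any finite subset of $\partial$ into any nonempty open subset of $\partial$.

If $N$ is a bounded normal subgroup of $G$, then $G/N$ acts on $\partial$ and $\ell$ is defined on $G/N$. Also $|g|$ and $go$ are determined by $gN$ up to a bounded error. We apply geometric terms and results to elements and subsets of $G/N$ by passing to preimages.

\subsection{Supersimple groups}
A group is \emph{supersimple} if it is interpretable in a supersimple theory; additional structure is allowed. Superstable groups are supersimple. \emph{Definable} means with parameters, imaginary sorts included. We refer to \cite{Wagner}, and work here in a monster model.

Fix an ordinal $\alpha$. If $\SU(a/E)<\omega^{\alpha+1}$, let $\dim(a/E)$ be the coefficient of $\omega^\alpha$ in $\SU(a/E)$. The Lascar inequalities give
$$\dim(a,b/E)=\dim(a/E,b)+\dim(b/E).$$
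If $X$ is type-definable over $E$, then $\dim X$ is the maximum of $\dim(a/E)$ for $a\in X$. A type-definable subgroup has bounded index exactly when it has the same $\SU$-rank as the ambient group; if it is relatively definable, its index is then finite. If $\SU(G)=\omega^\alpha n$, an element $g$ is generic over $E$ exactly when $\dim(g/E)=n$.

\begin{thm}[Wagner {\cite[Sections 5.4, 5.5]{Wagner}}; see also {\cite[Section 4]{PW}}]\label{wagner}
Let $G$ be a definable group with $\SU(G)=\omega^\alpha n+\beta$, where $\beta<\omega^\alpha$.

$(1)$ $G$ has a type-definable normal subgroup of rank $\omega^\alpha n$.

$(2)$ Let $\mathcal X$ be a family of definable subsets of $G$. Some finite product of members of $\mathcal X$ and their inverses contains a type-definable subgroup of rank $\omega^\alpha d$, where $d\geq\dim X$ for all $X\in\mathcal X$. If $\mathcal X$ is invariant under conjugation, the subgroup can be taken normal.

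$(3)$ Every type-definable subgroup is an intersection of definable subgroups.
\end{thm}

Taking normal cores in (3), a type-definable normal subgroup is an intersection of definable normal subgroups. Compactness then gives the following.

\begin{cor}\label{zit}
Let $X\subseteq G$ be definable. Some finite product of copies of $X^{\pm1}$ contains a definable subgroup of dimension at least $\dim X$. Some finite product of conjugates of $X^{\pm1}$ contains a definable normal subgroup of dimension at least $\dim X$. \qed
\end{cor}

\begin{thm}[Pillay, Scanlon and Wagner \cite{PSW}]\label{psw}
A supersimple division ring is commutative.
\end{thm}

\section{Flat subgroups and bounded sets}

In this section and the next, $G$ is any group acting irreducibly on $S$, with limit set $\partial$.

\begin{defn}
An unbounded subgroup $A$ is \emph{flat} if it has no hyperbolic element or fixes two distinct boundary points. Its limit set $F(A)$ then consists of one or two fixed points, which we call its \emph{poles}.
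\end{defn}

An unbounded abelian subgroup of $G/R$ is flat, because anything commuting on $\partial$ with a hyperbolic element $a$ fixes $a^+$ and $a^-$. By (H3), a subgroup of a flat group $A$ which fixes a boundary point outside $F(A)$ is bounded.

\begin{lem}\label{equi}
For every $r>0$ there is a constant $C(r)$ with the following property. If $A$ is flat, $t\in A$, and $\xi,\eta\in\partial$ are at distance at least $r$ from $F(A)$, then
$$\rho(t\xi,t\eta)\leq C(r)\rho(\xi,\eta).$$
\end{lem}

\begin{proof}
Write $F(A)=\{\theta,\theta'\}$, possibly with $\theta=\theta'$, and put $w=t^{-1}o$. We claim that
\begin{equation}\label{poles}
|t|\approx(\theta,w)+(\theta',w).
\end{equation}
If $\theta\neq\theta'$, this is \eqref{base} for the pair $\theta,\theta'$. If $\theta=\theta'$, the Busemann function $t\mapsto |t|-2(\theta,t^{-1}o)$ is a quasimorphism on $A$ whose defect is bounded in terms of $\delta$. Its homogenization vanishes, since $\ell=0$ on $A$. So it is bounded by its defect, which proves the claim.

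For distinct $\xi,\eta\notin F(A)$ put
$$Q(\xi,\eta)=(\xi,\eta)-\tfrac12\bigl[(\xi,\theta)+(\xi,\theta')+(\eta,\theta)+(\eta,\theta')\bigr].$$
Applying \eqref{base} to each of the five terms, we find
$$Q(t\xi,t\eta)-Q(\xi,\eta)\approx(\theta,w)+(\theta',w)-|t|\approx0.$$
Now $(t\xi,t\eta)\geq Q(t\xi,t\eta)$, and under our hypothesis $(\xi,\eta)-Q(\xi,\eta)$ is bounded in terms of $r$. The lemma follows.
\end{proof}

\begin{lem}\label{double}
Let $A,B$ be flat, where $B$ has two poles and $F(A)\cap F(B)=\emptyset$. Let $\gamma,\gamma'\in\partial\setminus F(B)$ be distinct, and let $t_j\in A$, $s_j\in B$.

$(1)$ If $|s_j|\to\infty$, then along a subsequence $s_j\gamma$ and $s_j\gamma'$ tend to the same pole $\zeta$ of $B$, and the distances from $t_js_j\gamma$ and $t_js_j\gamma'$ to $t_j\zeta$ tend to $0$.

$(2)$ If $t_js_j\gamma$ and $t_js_j\gamma'$ tend to the same point outside $F(A)$, then $|s_j|\to\infty$.
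\end{lem}

\begin{proof}
The first assertion follows from (H3), (H2) and Lemma \ref{equi}. For the second, Lemma \ref{equi} applied to $t_j^{-1}$ gives $\rho(s_j\gamma,s_j\gamma')\to0$, and \eqref{base} then forces $|s_j|\to\infty$.
\end{proof}

The next lemma is a rank one form of an idea of Abels, Margulis and Soifer \cite{AMS}.

\begin{lem}\label{proper}
Let $a,b$ be independent hyperbolic elements and $c>0$. The set of $x\in G$ with $\ell(x),\ell(xa),\ell(xb)\leq c$ is bounded.
\end{lem}

\begin{proof}
Suppose it contains a sequence with $|x_j|\to\infty$, and put $y_j=x_j^{-1}o$. By (H1), both $(x_jo,y_j)$ and $(x_jao,a^{-1}y_j)$ tend to infinity. Since $d(x_jo,x_jao)=|a|$, we get $(y_j,a^{-1}y_j)\to\infty$. Hence $(y_j,a^my_j)\to\infty$ for each fixed $m$.

Suppose a subsequence of $(y_j)$ stays outside a neighbourhood of $a^-$. On it, $a^my_j\to a^+$ uniformly in $j$ as $m\to\infty$, so the subsequence tends to $a^+$. Thus some subsequence always tends to $a^+$ or $a^-$. By the same argument, a further subsequence tends to $b^+$ or $b^-$, a contradiction.
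\end{proof}

We call $Y\subseteq G$ \emph{dense at infinity} if for all $\xi,\eta\in\partial$ there are $y_j\in Y$ with $y_jo\to\xi$ and $y_j^{-1}o\to\eta$.

\begin{lem}\label{sparse}
If $Y$ is not dense at infinity, there is an infinite sequence of translates $u_iYv_i^{-1}$ such that any three terms have bounded intersection.
\end{lem}

\begin{proof}
There are neighbourhoods $U,V$ in $\bar S$ of points of $\partial$ such that each $y\in Y$ satisfies $yo\notin U$ or $y^{-1}o\notin V$. Choose an infinite discrete subset of $\partial$, and neighbourhoods $W_i$ of its points so small that the Gromov product is bounded on $W_i\times W_j$ whenever $i\neq j$. By (H2) and (H4) there are $u_i,v_i\in G$ with
$$u_i(\bar S\setminus U)\subseteq W_i,\qquad v_i(\bar S\setminus V)\subseteq W_i.$$
If $x\in u_iYv_i^{-1}$, then $xv_io\in W_i$ or $x^{-1}u_io\in W_i$. If $x$ lies in three translates, the same alternative holds for two indices $i\ne j$, say the first. As $(xv_io,xv_jo)\geq|x|-|v_i|-|v_j|$, this bounds $|x|$. The second alternative is symmetric.
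\end{proof}

\section{Projective actions on the limit set}

Put $\Gamma=G/R$, a group of homeomorphisms of $\partial$, and let $\|g\|=\sup_{\xi\in\partial}\rho(g\xi,\xi)$. We call an abelian subgroup $A\leq\Gamma$ \emph{full} if it is unbounded and $A\xi$ is dense in $\partial$ for every $\xi\in\partial\setminus F(A)$.

Suppose $g$ centralizes a full subgroup $A$, and $\xi,g\xi$ are at distance at least $r$ from $F(A)$. For $t\in A$ we have $\rho(gt\xi,t\xi)=\rho(tg\xi,t\xi)$. So Lemma \ref{equi} and the density of $A\xi$ give
\begin{equation}\label{norm}
\|g\|\leq C(r)\rho(g\xi,\xi).
\end{equation}

\begin{thm}[Tits \cite{Tits}; see also \cite{Kerby}]\label{tits}
A sharply $3$-transitive group with abelian two-point stabilizers is $\PGL_2(L)$ acting on $\mathbb P^1(L)$, for a commutative field $L$.
\end{thm}

\begin{prop}\label{criterion}
Suppose that:

$(1)$ $\Gamma$ has a full subgroup with two poles;

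$(2)$ for all $g\in\Gamma$ and $\varepsilon>0$ there is $h\in\Gamma$ such that $\|h\|<\varepsilon$ and $hg$ centralizes a full subgroup.

\noindent Then $\partial$ can be identified with $\mathbb P^1(L)$, for some field $L$, so that $\Gamma\leq\PGL_2(L)$.
\end{prop}

\begin{proof}
For $A\leq\Gamma$, let $\bar A$ be the set of bijections $f$ of $\partial$ for which there are $t_j\in A$ with $t_j\to f$ and $t_j^{-1}\to f^{-1}$ uniformly. All these maps are uniformly continuous. Hence $\bar A$ is a group, and it is abelian if $A$ is. The inequality of Lemma \ref{equi} passes to $\bar A$.

\smallskip
\noindent\emph{Claim 1. Only the identity of $\bar\Gamma$ fixes three points.}

Let $\xi_1,\xi_2,\xi_3$ have mutual distances greater than $4r$, and put $m(g)=\max_i\rho(g\xi_i,\xi_i)$. Suppose $m(g)<r$ and $g$ centralizes a full subgroup $A$. Some $\xi_i$ is at distance at least $2r$ from $F(A)$, so \eqref{norm} gives $\|g\|\leq C(r)m(g)$. The constant does not depend on $A$. By (2), the inequality therefore holds for all $g\in\Gamma$ with $m(g)<r$, and then for all such $g\in\bar\Gamma$. The claim follows.

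\smallskip
\noindent\emph{Claim 2. If $A$ is full, then $\bar A$ is transitive on $\partial\setminus F(A)$.}

Let $\xi,\eta\notin F(A)$ and choose $t_j\in A$ with $t_j\xi\to\eta$. By Lemma \ref{equi} there is $C$ such that, for large $i,j$ and all $s\in A$,
$$\rho(t_is\xi,t_js\xi)=\rho(st_i\xi,st_j\xi)\leq C\rho(t_i\xi,t_j\xi).$$
Since $A\xi$ is dense, $(t_j)$ is uniformly Cauchy. The same lemma shows that $t_j^{-1}\eta\to\xi$, so $(t_j^{-1})$ is uniformly Cauchy too. As $\partial$ is complete, the two sequences converge to mutually inverse maps, and the first sends $\xi$ to $\eta$.

\smallskip
\noindent\emph{Claim 3. $\bar\Gamma$ is $3$-transitive.}

Let $A$ be full with poles $\theta\neq\theta'$. Choose a conjugate $A_1$ with $\theta\notin F(A_1)$. Then choose a conjugate $A_2$ whose poles $\zeta,\zeta'$ are both very close to $\theta$. By Claim 2, some $t\in\bar A_1$ sends $\zeta$ to $\theta$. By Lemma \ref{equi}, $t\zeta'$ is close to $\theta$, so we may assume $t\zeta'\neq\theta'$.

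The groups $\bar A$ and $t\bar A_2t^{-1}$ fix $\theta$. They are transitive on the complements of $\{\theta,\theta'\}$ and $\{\theta,t\zeta'\}$ respectively. So the stabilizer of $\theta$ is transitive on $\partial\setminus\{\theta\}$. Since $\bar A_1$ moves $\theta$, the group $\bar\Gamma$ is $2$-transitive, and Claim 2 makes it $3$-transitive.

\smallskip
Thus $\bar\Gamma$ is sharply $3$-transitive. The stabilizer of $\theta$ and $\theta'$ is regular on the other points and contains the transitive group $\bar A$. So it equals $\bar A$, and Theorem \ref{tits} applies.
\end{proof}

\section{Normal subgroups of supersimple groups}

Let now $G$ be supersimple and act irreducibly on $S$. Form a many-sorted structure containing the supersimple structure, the space $S$, the action, the real numbers, and enough iterated power sets to express the statements of Sections 2.1, 3 and 4. \emph{In Sections 5--7 we replace it by a highly saturated and homogeneous elementary extension.}

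The words \emph{definable}, \emph{type} and \emph{generic} always refer to the original supersimple language. Sets definable in the large structure are called \emph{internal}; thus definable sets are internal. Geometric terms have their internal meaning. For example, a set is bounded if $|\cdot|$ is bounded on it by a possibly nonstandard real. By transfer, the results of Sections 2.1, 3 and 4 hold for internal objects.

Among the bounded definable normal subgroups of $G$, choose $N$ with $\SU(G/N)$ minimal. The quotient is infinite. Write $\SU(G/N)=\omega^\alpha n_0+\beta$ with $n_0>0$ and $\beta<\omega^\alpha$, and compute dimensions with this $\alpha$.

\begin{lem}[Maximum principle]\label{max}
Every bounded definable subset of $G/N$ has dimension $0$.
\end{lem}

\begin{proof}
Suppose $X$ is bounded, definable and of positive dimension. A finite product of conjugates of $X^{\pm1}$ is bounded. By Corollary \ref{zit}, $G/N$ has a bounded definable normal subgroup of positive dimension. The quotient by it has smaller dimension, hence smaller rank. This contradicts the choice of $N$.
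\end{proof}

By saturation, a type of positive dimension in $G/N$ therefore has a realization outside any given bounded internal set.

\begin{lem}\label{radical}
$R$ is definable, and $R/N$ is the set of elements of $G/N$ whose conjugacy class has dimension $0$.
\end{lem}

\begin{proof}
Let $G_0$ be a type-definable normal subgroup of $G/N$ of rank $\omega^\alpha n_0$. Every definable normal subgroup containing it is unbounded, hence irreducible. By saturation, $G_0$ contains independent hyperbolic elements $a,b$. Let $R_m$ be the normal core in $G/N$ of $C(a^{m!})\cap C(b^{m!})$. It is definable and fixes four boundary points, so $R_m\leq R/N$.

Suppose the class of $g$ has dimension $0$. Then $C_{G_0}(g)$ has dimension $n_0$, hence rank $\omega^\alpha n_0$, hence finite index $m$ in $G_0$. The same holds for each conjugate of $g$, so $g\in R_m$. Conversely, the class of an element of $R/N$ is bounded and so has dimension $0$. Thus $R/N$ is the increasing union of the $R_m$. It is internal, so by saturation it equals one of them.
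\end{proof}

Since $\SU(G/R)\leq\SU(G/N)$, we may and do take $N=R$. Put $\Gamma=G/R$.

\begin{prop}\label{socle}
$\Gamma$ has a definable simple normal subgroup $H$ with trivial centralizer. It acts irreducibly with limit set $\partial$, and $\SU(H)=\omega^\alpha n$ for some $n>0$.
\end{prop}

\begin{proof}
By Lemma \ref{radical}, nontrivial conjugacy classes have positive dimension. By Corollary \ref{zit}, every nontrivial normal subgroup of $\Gamma$, definable or not, contains a definable normal subgroup of positive dimension.

Choose a nontrivial definable normal subgroup of least rank. The nontrivial definable normal subgroups of $\Gamma$ inside it have finite index in it. They admit no infinite strictly descending chain: the intersection would be nontrivial by saturation, and would contain one of infinite index. So there is a minimal one, $H$. It is a minimal normal subgroup of $\Gamma$ and has positive dimension.

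By (H4), $H$ is irreducible with limit set $\partial$. Its centralizer fixes the attracting points of its hyperbolic elements, which are dense, and so is trivial. Hence $H$ is the only minimal normal subgroup of $\Gamma$.

All this applies equally to the preimage of $H$ in $G$, whose kernel on $\partial$ is again $R$. So $H$ has a unique minimal normal subgroup. That subgroup is normal in $\Gamma$ and thus equals $H$. Therefore $H$ is simple, and Theorem \ref{wagner}(1) gives the form of its rank.
\end{proof}

\section{Generic sets and abelian subgroups}

We now work in the simple group $H$, of rank $\omega^\alpha n$, and add its parameters to the language.

\begin{lem}\label{generic}
Every definable subset $Y\subseteq H$ of dimension $n$ is dense at infinity. Consequently every generic type of $H$ has a hyperbolic realization.
\end{lem}

\begin{proof}
Suppose $Y$ is defined over $E$ and is not dense at infinity. Take translates $u_iYv_i^{-1}$ as in Lemma \ref{sparse}. By Ramsey's theorem and saturation, we may assume that $(u_i,v_i)_{i<\omega}$ is indiscernible over $E$, the triple intersections remaining bounded.

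Choose $y\in u_0Yv_0^{-1}$ with $\dim(y/E,u_0,v_0)=n$. Its rank is maximal, so $y$ is independent from $(u_0,v_0)$ over $E$. In a simple theory, the copies of a nonforking type along an indiscernible sequence have a common realization independent from the whole sequence \cite{KP}. Hence the triple intersections have dimension $n$, contrary to Lemma \ref{max}. The last assertion follows from (H2) and saturation.
\end{proof}

\begin{lem}\label{product}
Let $A,B,A'$ be abelian subgroups of $H$ of positive dimension, definable over $E$. Suppose $B$ and $A'$ have two poles each, and $F(B)$ is disjoint from $F(A)\cup F(A')$. If $t\in A$, $s\in B$, $t'\in A'$ and $\dim(s/E)>0$, then
$$\dim(tst'/E)=\dim(t,s,t'/E).$$
\end{lem}

\begin{proof}
Put $x=tst'$ and $F(A')=\{\gamma,\gamma'\}$. The definable set $B\cap AxA'$ is bounded. Indeed, if $x=t_js_jt_j'$ with $|s_j|\to\infty$, then Lemma \ref{double}(1) gives $x\gamma=x\gamma'$, which is absurd. Hence $\dim(s/E,x)=0$.

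Given $x$ and $s$, the element $t$ is determined modulo $A\cap sA's^{-1}$, and it determines $t'$. It remains to show that this group has dimension $0$. Its dimension depends only on $\operatorname{tp}(s/E)$. By Lemma \ref{double}(1), the set of $s_1\in B$ with $s_1\gamma\in F(A)$ is bounded, so we may assume $s\gamma\notin F(A)$. Then $A\cap sA's^{-1}$ fixes a point outside $F(A)$, and is bounded.
\end{proof}

\begin{lem}\label{centre}
If $a\in H$ is hyperbolic and $T=C_H(a)$, then $\dim Z(T)=\dim T$.
\end{lem}

\begin{proof}
The group $T$ fixes $a^+$ and $a^-$. By (H3), every subset of $T$ on which $\ell$ is constant is bounded. So the conjugacy classes of $T$ and the fibres of its power maps $u\mapsto u^m$, $m\geq1$, have dimension $0$.

Let $T_0\leq T$ be type-definable of rank $\omega^\alpha\dim T$. Every element of $T$ centralizes a subgroup of finite index in $T_0$. By compactness these indices are at most some $m$. Then $u^{m!}\in Z(T)$ for all $u\in T_0$, and the result follows.
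\end{proof}

Write $c(g)$ for the conjugacy class of $g$, viewed as an imaginary element. If $h$ is generic over $E,g$, then $\dim(g^h/E,g)=n-\dim C_H(g)$. Since $c(g^h)=c(g)$ and $\dim(g^h/E)\leq n$, additivity gives
\begin{equation}\label{class}
\dim(c(g)/E)\leq\dim C_H(g).
\end{equation}

\begin{prop}\label{three}
We have $n=3k$ for an integer $k$, and $\dim Z(C_H(x))=k$ for every generic $x$. Every definable abelian subgroup of $H$ has dimension at most $k$, and there is one of dimension $k$ with two poles.
\end{prop}

\begin{proof}
Let $x$ be generic. The dimensions of $C_H(x)$ and of $A=Z(C_H(x))$ depend only on the type of $x$. To compute them we may assume $x$ hyperbolic, by Lemma \ref{generic}. They are then equal by Lemma \ref{centre}. If they are positive, apply Lemma \ref{product} with $A'=A$ and with $B$ a conjugate of $A$ whose poles are outside $F(A)$. In either case we obtain
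\begin{equation}\label{lower}
3\dim C_H(x)\leq n.
\end{equation}

Fix independent hyperbolic elements $a,b\in H$, and realize a given generic type by an element $x$ generic over $a,b$. By Lemma \ref{proper}, the definable set
$$\{y: c(y)=c(x),\ c(ya)=c(xa),\ c(yb)=c(xb)\}$$
is bounded, so it has dimension $0$. By \eqref{class},
$$n\leq\dim C_H(x)+\dim C_H(xa)+\dim C_H(xb).$$
The three elements are generic, so \eqref{lower} shows that each summand equals $n/3$.

For a hyperbolic generic $x$, the group $Z(C_H(x))$ has two poles. Taking conjugates of it for $B$ and $A'$ in Lemma \ref{product}, we get $\dim A+2k\leq n$ for every definable abelian $A$.
\end{proof}

\begin{prop}\label{dense}
Let $A\leq H$ be definable and abelian, and let $X\subseteq A$ be definable of dimension $k$. Then $X\xi$ is dense in $\partial$ for every $\xi\in\partial\setminus F(A)$. In particular $A$ is full.
\end{prop}

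\begin{proof}
Let $\eta\in\partial\setminus F(A)$ and $\varepsilon>0$. Fix a definable abelian subgroup $A'$ of dimension $k$ with poles $\gamma\neq\gamma'$. By Lemma \ref{equi}, there is a neighbourhood $W$ of $\xi$ such that $\rho(t\zeta,t\xi)<\varepsilon$ for all $\zeta\in W$ and $t\in A$. Choose a conjugate $B$ of $A'$ with both poles in $W\setminus(F(A)\cup F(A'))$.

By Lemma \ref{product}, the set $XBA'$ has dimension $3k=n$. So it is dense at infinity. Choose $x_j=t_js_jt_j'\in XBA'$ such that $x_jo\to\eta$ and $x_j^{-1}o$ tends to a point other than $\gamma,\gamma'$. By (H2),
$$t_js_j\gamma=x_j\gamma\to\eta,\qquad t_js_j\gamma'=x_j\gamma'\to\eta.$$
By the two parts of Lemma \ref{double}, along a subsequence $t_j\zeta\to\eta$ for some pole $\zeta$ of $B$. Since $\zeta\in W$, we get $\rho(t_j\xi,\eta)<2\varepsilon$ for some $j$. As $\partial\setminus F(A)$ is dense in $\partial$, this proves the proposition.
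\end{proof}

\begin{cor}\label{linear}
There are a field $L_0$ and an identification of $\partial$ with $\mathbb P^1(L_0)$ under which $H\leq\PGL_2(L_0)$.
\end{cor}

\begin{proof}
We check the hypotheses of Proposition \ref{criterion}. Let $A$ be definable and abelian of dimension $k$, with two poles. It is full, which gives (1).

Let $g\in H$ and $\varepsilon>0$. By Proposition \ref{dense} and \eqref{norm}, every definable subset of $A$ of dimension $k$ contains some $t$ with $\|t\|<\varepsilon/3$. By saturation, every type of dimension $k$ in $A$ has such a realization. The same holds in a conjugate $B$ with $F(B)\cap F(A)=\emptyset$.

Let $E$ contain $g$ and the parameters of $A$ and $B$. Choose successively $t\in A$, $s\in B$, $t'\in A$, each of norm less than $\varepsilon/3$, with $\dim(t,s,t'/E)=3k$. Then $h=tst'$ satisfies $\|h\|<\varepsilon$, and it is generic over $E$ by Lemma \ref{product}. So $hg$ is generic. It centralizes $Z(C_H(hg))$, which is full by Propositions \ref{three} and \ref{dense}. This gives (2).
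\end{proof}

\section{Interpreting the field}

The field $L_0$ comes from a completion, and nothing so far makes it definable. Let $L$ be its algebraic closure. Being infinite and simple, $H$ is Zariski dense in $\PGL_2(L)$.

We recall two facts about $\PGL_2(L)$. First, the centralizer of a nontrivial element is a maximal unipotent subgroup, a maximal torus, or, for a semisimple involution, the normalizer of a maximal torus. Second, suppose $a,b$ are invertible matrices without a common eigenvector. Then $1,a,b$ are linearly independent, and their orthogonal complement for the trace form is spanned by the invertible matrix $p=ab-ba$. Traceless matrices have scalar squares. So in $\PGL_2(L)$ we have $p^2=1$, and $p$ inverts the invertible elements of $L+La$ and of $L+Lb$.

Let $\hat H$ be the group of elements of $\PGL_2(L)$ which normalize $H$ and induce a definable automorphism of it. For $p\in\hat H$ we identify the coset $Hp$ with $H$ by $hp\mapsto h$. Conjugation by $H$ is then definable on $Hp$. The next lemma is an estimate of Larsen--Pink type; compare \cite{HW}.

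\begin{lem}\label{trace}
Let $p\in\hat H$. A definable set $Y\subseteq Hp$ on which $\tr^2/\det$ is constant has dimension at most $2k$. If $p\neq1$, then $\dim C_H(p)=k$.
\end{lem}

\begin{proof}
For $1\neq y\in Hp$, the group $C_H(y)$ has a definable abelian subgroup of finite index, so its dimension is at most $k$. The proof of \eqref{class} applies to $H$-conjugacy classes in $Hp$. Hence $\dim(c(y)/E)\leq k$ for all $y\in Hp$, where $E$ contains the relevant parameters.

Fix $a,b\in H$ without a common fixed point, and use representatives of determinant $1$. For $y\in Y$, the classes $c(ay)$ and $c(by)$ determine $\tr y$, $\tr ay$ and $\tr by$ up to signs. The matrices with three prescribed such traces form an affine line of direction $ab-ba$. On that line the determinant is a polynomial of degree exactly $2$. So $y\mapsto(c(ay),c(by))$ is finite-to-one on $Y$, and $\dim Y\leq2k$. Taking $Y=p^H$ gives $\dim C_H(p)\geq k$.
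\end{proof}

In the next proof, the use of an involution inverting two tori follows the approach of Mustafin and Poizat \cite{MP}. The plane is the classical one from Bachmann's geometry of involutions; see \cite[Chapter 8]{BN}.

\begin{lem}\label{unipotent}
$H$ contains a nontrivial unipotent element.
\end{lem}

\begin{proof}
Suppose not. By Lemma \ref{trace}, $\hat H$ has none either. Put $H_0=\{a\in H:a^2\neq1\}$. For $a\in H_0$, the group $C_H(a)$ has dimension $k$ and is Zariski dense in a maximal torus.

\smallskip
\noindent\emph{Claim. There is $m$ such that $H=(C_H(a)C_H(b))^m$ for all noncommuting $a,b\in H_0$.}

Such $a,b$ have no common fixed point, for otherwise their commutator would be unipotent. So $C_H(a)$ and $C_H(b)$ generate a Zariski dense group. Hence there are three conjugates $T_1,T_2,T_3$ of $C_H(a)$ under this group such that the product map of their Zariski closures is dominant. This map is generically finite.

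Choose $t_i\in T_i$ successively, each of dimension $k$ over the parameters and the preceding choices. By avoiding finitely many values at each step, we can arrange that the fibre over $t_1t_2t_3$ is finite. So $\dim T_1T_2T_3=3k$. By Corollary \ref{zit}, some power of $C_H(a)C_H(b)$ contains a definable subgroup of dimension $3k$. This subgroup has finite index, so it is $H$. Saturation makes the power uniform, and the claim is proved.

\smallskip
For such $a,b$, the involution $p=ab-ba$ inverts $C_H(a)$ and $C_H(b)$. By the claim it normalizes $H$ and induces the automorphism
$$\sigma_{a,b}:\ u_1v_1\cdots u_mv_m\longmapsto u_1^{-1}v_1^{-1}\cdots u_m^{-1}v_m^{-1},$$
where $u_i\in C_H(a)$ and $v_i\in C_H(b)$. This is definable uniformly in $a,b$. So $p\in\hat H$. In particular $p$ is not unipotent, and the characteristic is not $2$.

For $a\in H_0$, let $[a]$ be the point of the projective plane $\mathbb P(\mathfrak{sl}_2(L))$ given by the traceless part of $a$. Let $\Pi$ be the set of these points. It is Zariski dense, and none of its points is isotropic for the trace form. If $[a]\neq[b]$, the unique point orthogonal to both is spanned by $p=ab-ba$. By Lemma \ref{trace}, $C_H(p)$ contains some $g\in H_0$, and $[g]$ is this point. Therefore $\Pi$, together with the lines $x^\perp$ for $x\in\Pi$, is a projective subplane.

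This plane is interpretable. Indeed, $[a]=[b]$ exactly when $a$ and $b$ commute. Also, $[a]\perp[g]$ exactly when $\sigma_{a,b}(g)=g$ for some $b\in H_0$ not commuting with $a$. So in a suitable frame $\Pi=\mathbb P^2(K)$, where $K$ is an interpretable subfield of $L$.

Orthogonality sends $K$-rational points to $K$-rational lines. Hence in this frame the trace form is proportional to a form over $K$. That ternary form is anisotropic over $K$, so it yields a quaternion division algebra over $K$. This contradicts Theorem \ref{psw}.
\end{proof}

\begin{prop}\label{field}
$H$ is conjugate in $\PGL_2(L)$ to $\PSL_2(K)$ for a subfield $K$. The field $K$ is interpretable, of dimension $k$, and the isomorphism $H\cong\PSL_2(K)$ is definable.
\end{prop}

\begin{proof}
We may assume that a nontrivial unipotent $u\in H$ fixes $\infty$. Then $U=C_H(u)$ has dimension $k$. It consists of the translations $z\mapsto z+x$, with $x$ in an additive subgroup $D$ of $L$. We identify $D$ with $U$.

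The stabilizer of $\infty$ is the definable group $B=N_H(U)$. Distinct conjugates of $U$ meet trivially, so their union has dimension $k+\dim H/B$. Lemma \ref{trace} gives
\begin{equation}\label{borel}
\dim H/B\leq k.
\end{equation}
So there is $s\in B\setminus U$. After an affine change of coordinate, $s$ fixes $0$ and $1\in D$. The group $C_B(s)$ has dimension $k$ and consists of maps $z\mapsto\lambda z$, with $\lambda$ in a subgroup $M$ of $L^*$. Let $K$ be the ring generated by $M$. Then $KD\subseteq D$, so $K\subseteq D$.

We show that $K=D$ is a definable field, by a variant of Zil$'$ber's argument. The set $M\subseteq D$ is definable of dimension $k$. By Corollary \ref{zit}, there is a definable additive subgroup $D_0\leq K$ of dimension $k$ whose elements are sums of boundedly many elements of $\pm M$. Thus multiplication $D_0\times D\to D$ is definable.

For nonzero $x,x'\in D$, the subgroups $xD_0$ and $x'D_0$ of $D$ have dimension $k=\dim D$, and so does their intersection. Hence the field of fractions $K'$ of $K$ contains $D$ and consists of the quotients $y/z$ with $y,z\in D_0$, $z\neq0$. Moreover, the pairs $(y,z)$ representing a given element form a set of dimension $k$. Equality, addition and multiplication of such quotients are definable by clearing denominators. So $K'$ is an interpretable field of dimension $k$, in which $D$ embeds definably.

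Apply Theorem \ref{wagner}(2) to the minimal normal subgroup $(K',+)$ of the affine group of $K'$. It shows that $\SU(K')=\omega^\alpha k$. So $D_0$, and hence $K$, has finite additive index in $K'$. The finite $K$-module $K'/K$ is killed by some nonzero $e\in K$. Thus $K'=eK'\subseteq K$, and $K=D=K'$.

Choose $g\in H\setminus B$. After conjugating by a translation, we may assume $g\infty=0$. Then
$$gUg^{-1}=\{z\mapsto z/(yz+1):y\in\kappa K\}$$
for some $\kappa\in L^*$. The elements of $UgUg^{-1}$ with $y\neq0$ send $\infty$ to the points $x+y^{-1}$, where $x\in K$. If $\kappa\notin K$, distinct pairs $(x,y)$ give distinct points. Then $\dim H/B\geq2k$, contrary to \eqref{borel}.

So $\kappa\in K$, and $U$ and $gUg^{-1}$ generate $\PSL_2(K)$ in boundedly many steps. Both are definably parametrized by $K$, so the inclusion of $\PSL_2(K)$ in $H$ is definable. Its image has dimension $3k$, and is therefore $H$.
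\end{proof}

\section{Proofs of the main results}

\noindent\textbf{Proof of Theorem \ref{thm1}.}
Once the defining formulas are fixed, the conclusion is a first-order statement about the large structure of Section 5. So it is enough to prove it in the elementary extension, with an internal absolute value.

There $R$ is definable by Lemma \ref{radical}. By Propositions \ref{socle} and \ref{field}, $\Gamma=G/R$ acts faithfully by conjugation on its normal subgroup $H=\PSL_2(K)$. Each maximal unipotent subgroup of $H$ is unbounded and abelian, so it has a pole. By Corollary \ref{linear}, this is its only fixed point on $\partial$. In this way we identify $\mathbb P^1(K)$, equivariantly, with a subset of $\partial$.

Let $T$ be the group of maps $t_\lambda:z\mapsto\lambda^2z$, for $\lambda\in K^*$. It is unbounded, with poles $0$ and $\infty$. Let $2v(\lambda)$ be the translation length of $t_\lambda$, counted positively towards $0$. Signed translation length is a homogeneous quasimorphism on the abelian group $T$. So $v$ is a nonzero homomorphism.

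We show that $\Gamma\leq\PGL_2(K)$. Every automorphism of $\PSL_2(K)$ is induced by a semilinear projective map \cite{Dieudonne}. Let $g\in\Gamma$, and let $\varphi$ be the associated automorphism of $K$; it is definable. Multiplying $g$ by an element of $H$, we may assume that it fixes $0$ and $\infty$. Then $gt_\lambda g^{-1}=t_{\varphi(\lambda)}$, so $v\circ\varphi=v$. By (H3), the definable group $\{t_{\varphi(\lambda)/\lambda}:\lambda\in K^*\}$ is bounded, hence of dimension $0$. So the fixed field of $\varphi$ has dimension $k$. A proper definable extension of that field would have dimension at least $2k$. Thus $\varphi=1$, as required.

Finally, for $x\in K^*\subseteq\partial$ put $f(x)=(x,0)-(x,\infty)$. By \eqref{base}, \eqref{poles} and (H3), the quantity $f(\lambda^2x)-f(x)-2v(\lambda)$ is bounded. The squares have the same rank as $K^*$, hence finite index. So $f-v$ is bounded. It follows that $v$ is bounded below on a subset of $K^*$ exactly when that subset stays outside a neighbourhood of $\infty$ in $\partial$.

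The map $z\mapsto z+1$ acts as a homeomorphism of $\partial$ fixing $\infty$. Hence, putting $v(0)=\infty$, there is $C$ such that $v(x)\geq0$ implies $v(x+1)\geq-C$. By Artin's criterion \cite[Chapter 1]{Artin}, a positive power of $e^{-v}$ is an absolute value. It has the stated property. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{thm2}.}
Suppose $S$ is a simplicial tree, and work in the setting of Section 6. Let $A$ be definable and abelian of dimension $k$, with two poles. It acts by translations on the line joining its poles. By transfer, some $a\in A$ has least positive translation length.

Squaring has bounded fibres on $A$, so the set of squares has dimension $k$. The projection from $\partial\setminus F(A)$ to the line is locally constant. Fix $\xi\in\partial\setminus F(A)$. By Proposition \ref{dense}, there is $t\in A$ such that $t^2\xi$ and $a\xi$ have the same projection. Then $\ell(t)=\ell(a)/2$, a contradiction.

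The other assertions follow, because the remaining amalgams and HNN-extensions act irreducibly on their Bass--Serre trees. \qed

\medskip
\noindent\textbf{Proof of Corollary \ref{cor1}.}
The group $G$ is infinite, and a saturated extension of it has no proper nontrivial definable normal subgroup. By Theorem \ref{wagner}, its rank has the form $\omega^\alpha n$. If all conjugacy classes had dimension $0$, all centralizers would have finite index and $G$ would be abelian. So the set of commutators has positive dimension. By Corollary \ref{zit}, every element is a product of boundedly many commutators. Hence every homogeneous quasimorphism on $G$ is zero.

If the action were not irreducible, $G$ would fix a boundary point, since it has no subgroup of index $2$. The homogeneous Busemann quasimorphism at that point would be nonzero on a hyperbolic element \cite[Section 3]{CCMT}. So the action is irreducible and Theorem \ref{thm1} applies. Finally, infinite superstable fields are algebraically closed \cite{CS}. \qed

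\medskip
\noindent\textbf{Proof of Corollary \ref{cor2}.}
In an acylindrical action, an unbounded subgroup is virtually cyclic or irreducible \cite[Theorem 1.1]{Osin}. In Theorem \ref{thm1}, the preimage of the diagonal group is unbounded and is neither. This proves the first assertion. For the second, $\PSL_2(K)$ has finite index in $G/R$. It is not finitely generated, because an infinite field is not a finitely generated ring. \qed

\medskip
\noindent\textbf{Proof of Corollary \ref{cor3}.}
We may assume that $L$ is algebraically closed. If $G$ is not soluble-by-finite, it is Zariski dense. Pass to a saturated elementary extension of the pair $(L,G)$. Then some $g\in G$ has a transcendental eigenvalue ratio. Choose a real valuation of $L$ which is nonzero on this ratio.

The element $g$ is hyperbolic on the associated real tree. By Zariski density, the action of $G$ is irreducible, and its limit set contains infinitely many points of $\mathbb P^1(L)$. So $R=1$. Theorem \ref{thm1} gives an interpretable field and a definable isomorphism, and their existence passes back to the original group. \qed

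\section{Remarks}

\textbf{(1)} The second case of \cite[Theorem 1.7]{OH}, the one resembling a bad group, never occurs. By Corollary \ref{cor1}, its simple section would be $\PSL_2(K)$. The preimage of the upper triangular subgroup would then have smaller rank, act nontrivially on the tree, and fail to be nilpotent-by-finite. This contradicts the hypothesis of that theorem.

\smallskip
\textbf{(2)} Supersimplicity cannot be replaced by stability, since nonabelian free groups are stable \cite{Sela}. In Theorem \ref{thm2}, an additive dimension is not enough either, as $\PGL_2(\mathbb Q_p)$ shows. In that example the maximum principle fails, because $\PGL_2(\mathbb Z_p)$ is bounded and of full dimension. Irreducibility is needed too: $\mathbb Z$ and $\mathbb Z_2*\mathbb Z_2$ are superstable.

\smallskip
\textbf{(3)} We do not settle the Cherlin--Zil$'$ber conjecture, nor the question, recalled in \cite{OH}, of whether an infinite finitely generated $\omega$-stable group exists. What we obtain is a restriction on both. A counterexample to the conjecture has no hyperbolic element in any action on a hyperbolic space, and a finitely generated $\omega$-stable group has no irreducible action on such a space.

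\end{document}
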